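\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\L{{\mathbb L}}
\def\T{{\mathbb T}}
\def\HH{{\mathbb H}}
\def\O{{\mathcal O}}
\def\m{{\mathfrak m}}
\def\Var{\mathrm{Var}}
\def\Pic{\operatorname{Pic}}
\def\Sym{\operatorname{Sym}}
\def\PSL{\mathrm{PSL}}
\def\PGL{\mathrm{PGL}}

\begin{document}

\title[Projective spaces are zero divisors]
{Projective spaces are zero divisors in the Grothendieck ring of complex varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the class of every projective space of positive dimension is a zero divisor in the Grothendieck ring of varieties over $\C$, and over any other field of characteristic zero. In fact, for each prime $p$ there is a class of order $p$ which is fixed by multiplication by the affine line. Its relations come from vector bundles on genus one curves and from symmetric powers. To show that it is nonzero, we use quantum cohomology to construct an additive invariant of complex varieties with values in the Picard group of a modular curve.
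\end{abstract}

\maketitle

\section{Introduction}

The Grothendieck ring $K_0(\Var_k)$ of a field $k$ is generated by the isomorphism classes $[X]$ of $k$-varieties, subject to $[X]=[Z]+[X\setminus Z]$ for closed $Z\subset X$. Its multiplication is given by products of varieties. Write $\L=[\mathbb A^1]$, so that $[\P^n]=1+\L+\dots+\L^n$. Formulas involving projective bundles, discrepancies or quotient stacks often require division by $[\P^n]$. One would therefore like to know whether this division loses information.

We show that it does.

\begin{theorem}\label{Main}
Let $k$ be a field of characteristic zero and $p$ a prime number. There is a nonzero class $x\in K_0(\Var_k)$ such that
$$ px=0\qquad\text{and}\qquad \L x=x. $$
\end{theorem}

Such a class remains nonzero when $\L$ is inverted, and $f(\L)x=f(1)x$ for all $f\in\Z[t]$. Choosing $p$ to divide $f(1)$, we get the following.

\begin{corollary}\label{Cor}
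Let $f\in\Z[t]$ satisfy $f(1)\neq\pm1$. Then $f(\L)$ is a zero divisor in $K_0(\Var_k)$ and in $K_0(\Var_k)[\L^{-1}]$. In particular, this holds for $[\P^n]$ for every $n\geq1$.
\end{corollary}

Thus there are complex varieties $V,V'$ with $[V\times\P^1]=[V'\times\P^1]$, although $[V\times\mathbb A^r]\neq[V'\times\mathbb A^r]$ for all $r\geq 0$.

We obtain $x$ from the difference between a genus one fibration and its relative Picard variety of degree two. The next proposition is what shows that $x\neq0$. For a prime $N$ and an integer $a$ prime to $N$, let $c_a$ be the cusp $a/N$ of the complex modular curve $X_1(N)$.

\begin{proposition}\label{Key}
Let $N\geq5$ be a prime. There are a smooth projective geometrically connected surface $B$ over $\Q$, smooth projective threefolds $X,X'$ flat over $B$, and an additive map
$$ \mu:K_0(\Var_\C)\longrightarrow\Pic X_1(N) $$
with the following properties.
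\begin{enumerate}
\item The generic fiber of $X$ is a genus one curve $C$ with a divisor of degree $N$. The generic fiber of $X'$ is $\Pic^2_C$.
\item $\mu(\L y)=\mu(y)$ for all $y$, and $\mu([Z])=0$ if $\dim Z\leq2$.
\item $\mu([X_\C])=c_1$ and $\mu([X'_\C])=c_2$.
\end{enumerate}
\end{proposition}

Let us review earlier work. Poonen \cite{Poonen} found the first zero divisors in $K_0(\Var_\C)$, and Borisov \cite{Borisov} proved that $\L$ is one. Shinder and Zhang \cite{SZ} showed that $\L$ annihilates $[C]-[\Pic^2_C]$ for genus one curves of degree five. Recently Becerra and Lupercio \cite{BL}, using a relation of Ganz, constructed additive torsion of every order. Their classes survive in the dimension completion of $K_0(\Var_k)[\L^{-1}]$. There $[\P^n]$ is a unit, so it does not annihilate them. For the same reason, no invariant which extends to the completion can detect the class in Theorem \ref{Main}. Reduction modulo $\L$ cannot detect it either. For $k=\C$, we know of no earlier result deciding whether $[\P^n]$ is a zero divisor, for any $n\geq1$.

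The paper is arranged as follows. In \S\ref{SecCurves} we find relations among the classes of genus one curves. In \S\ref{SecModular} we prove the facts on modular curves that we need. In \S\ref{SecFib} we construct $X$ and $X'$ and compute their genus zero Gromov--Witten invariants. In \S\ref{SecQuantum} we define $\mu$ and prove Proposition \ref{Key}. Theorem \ref{Main} is deduced in \S\ref{SecProof}.

\begin{remark}
The construction of $\mu$ rests on Iritani's blow-up theorem \cite{Iritani}. The idea of obtaining additive invariants from the spectral blocks of the quantum connection is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. Here we attach to certain blocks a point of a curve, and keep the linear equivalence class of the sum of these points. The appearance of $\Gamma_1(N)$ for genus one fibrations, with the relative Picard varieties at different cusps, is known in the physics literature (\cite{CKS}, \cite{Schimannek}).
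\end{remark}

\begin{remark}
Motivic integration shows that $K$-equivalent smooth projective varieties have the same class in the completion. Whether their classes agree in $K_0(\Var_\C)[\L^{-1}]$ is not decided here.
\end{remark}

Throughout, $N\geq5$ is a prime and $\Delta=(\Z/N)^\times/\{\pm1\}$.

\section{Classes of genus one curves}\label{SecCurves}

\subsection{Notation}

Let $K$ be a field of characteristic zero, and let $C$ be a smooth projective genus one curve over $K$ with a divisor of degree $N$. For $a$ prime to $N$, the curve $C_a=\Pic^a_C$ depends only on the class $\langle a\rangle\in\Delta$. It again has a divisor of degree $N$, and $(C_a)_b\cong C_{ab}$.

Put $R=\Z[\Delta]$, and let $I\subset R$ be the augmentation ideal. Define an additive map
$$ e:R[t]\longrightarrow K_0(\Var_K),\qquad \langle a\rangle t^j\longmapsto[C_a]\L^j. $$
There is a morphism $C_b\to C_a$ for all $a,b$ prime to $N$. Hence $C_a\times C_b\cong\Pic^0_C\times C_b$, and
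\begin{equation}\label{SquareZero}
e(I[t])\cdot e(R[t])=0.
\end{equation}
Write $P_i=1+t+\dots+t^{i-1}$. For $0<i<N$, the fibers of $\Sym^iC_a\to C_{ai}$ are Severi--Brauer varieties of dimension $i-1$. Their Brauer classes are killed by $i$ and by $N$, so they are trivial. Therefore
\begin{equation}\label{SymClass}
[\Sym^iC_a]=e(P_i\langle ai\rangle)\qquad(0<i<N).
\end{equation}
We shall study the ideal $J=\{r\in I[t]: e(rR[t])=0\}$ of $R[t]$.

\subsection{A relation from vector bundles}

Put $\nu=\sum_{\delta\in\Delta}\delta$ and $\overline R=R/(\nu)$. Since $\nu I=0$, the ring $\overline R[t]$ acts on $I[t]$. The polynomial
$$ f=\sum_{j=1}^{N-1}\langle j\rangle t^j $$
satisfies $f(1)=2\nu$ and $f'(1)=N\nu$. Hence $f=(t-1)^2g$ in $\overline R[t]$, with $g$ monic. Put $\eta=\langle2\rangle-1\in I$.

The following relation is the genus one analogue of Thaddeus' sequence of flips \cite{Thaddeus}. We prove it directly.

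\begin{lemma}\label{Flips}
We have $g\eta\in J$.
\end{lemma}

\begin{proof}
Fix a line bundle $\Lambda$ of degree $N$ on $C$. Over an algebraically closed extension of $K$, consider the isomorphism classes of pairs $(V,s)$ of the following kind. The bundle $V$ has rank two and determinant isomorphic to $\Lambda$. The section $s$ is nonzero, and the line subbundle it generates has degree less than $N/2$ and is not a direct summand. We parametrize these pairs in two ways.

First, let $Z$ be the zero divisor of $s$, of degree $j$. The pair is determined by $Z$ and a line in $\operatorname{Ext}^1(\Lambda(-Z),\O(Z))$. This gives a $\P^{N-2j-1}$-bundle over $\Sym^jC$ for each $0\leq j<N/2$.

Second, by Atiyah's classification \cite{Atiyah}, $V$ is either the unique stable bundle $E$ of determinant $\Lambda$, or a sum $A\oplus A'$ of line bundles with $i=\deg A<N/2$. The bundle $E$ is globally generated, so a general extension of $\Lambda$ by $\O$ is stable. In particular $E$ is defined over $K$. It contributes $\P H^0(E)=\P^{N-1}$. In the split case write $s=(a,a')$. Our condition says that $a\neq0$ and that $a'$ is nonzero on the zero scheme $Z$ of $a$. Since $H^1(A'\otimes A^{-1})=0$, the pair is determined by $Z$ and an arbitrary line in $H^0(\Lambda(-Z)|_Z)$. This gives a $\P^{i-1}$-bundle over $\Sym^iC$ for each $0<i<N/2$.

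All these bundles are projectivizations of vector bundles defined over $K$, and locally they carry families of pairs. Isomorphism of pairs is thus a constructible correspondence over $K$ between the two parameter spaces, bijective on geometric points. In characteristic zero it follows that they have the same class. The same argument applies to every $C_a$. By (\ref{SymClass}) we get $e(\theta R[t])=0$, where
$$ \theta=\sum_{0<i<N/2}P_i\,(P_{N-2i}-P_i)\langle i\rangle. $$
Finally,
$$ (t-1)^2\theta=\sum_{0<i<N/2}(t^i+t^{N-i}-t^{2i}-t^{N-2i})\langle i\rangle=(1-\langle2\rangle^{-1})f, $$
so $g\eta=\langle2\rangle\theta$.
\end{proof}

\subsection{An application of symmetric powers}

\begin{lemma}\label{Adams}
If $r(t)\in J$ and all prime factors of $l\geq1$ are less than $N$, then $P_l(t)\,r(t^l)\in J$.
\end{lemma}

\begin{proof}
Since $P_l(t)P_{l'}(t^l)=P_{ll'}(t)$, we may assume $l<N$. The assignment $[V]\mapsto\sum_n[\Sym^nV]T^n$ extends to a homomorphism $y\mapsto Z_y(T)$ from $K_0(\Var_K)$ to the multiplicative group $1+TK_0(\Var_K)[[T]]$. By Totaro's lemma (\cite{Goettsche}, Lemma 4.4), $Z_{\L y}(T)=Z_y(\L T)$. We claim that, for $r\in I[t]$,
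$$ Z_{e(r)}(T)\equiv1+\sum_{l=1}^{N-1}e\bigl(\langle l\rangle P_l(t)\,r(t^l)\bigr)T^l\pmod{T^N}. $$
By (\ref{SquareZero}), the right side is also a homomorphism in $r$. For the generators $r=t^j(\langle a\rangle-1)$, the claim follows from (\ref{SymClass}) and (\ref{SquareZero}). Now apply the claim to $\langle a\rangle r$, for $r\in J$ and all $a$.
\end{proof}

\begin{proposition}\label{Finite}
Let $p$ be a prime with $2p+1<N$, and let $\m=(p,t-1)\subset\Z[t]$. Let $\mathfrak a\subset\Z[t]$ be the annihilator of
$$ (1+\L)([C_2]-[C_1]), $$
where $t$ acts as $\L$. Then there is no prime ideal $\mathfrak q$ with $\mathfrak a\subset\mathfrak q\subsetneq\m$.
\end{proposition}

\begin{proof}
Let $S$ be the quotient of $\overline R[t]$ by $g(t^2)$ and by $P_l(t)g(t^l)$ for all $l$ as in Lemma \ref{Adams}. By the two lemmas, these elements multiply $P_2\eta$ into $J$. Hence $\mathfrak a$ contains the kernel of $\Z[t]\to S$. Since $g$ is monic, $S$ is finite over $\Z$.

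Suppose that $\mathfrak q$ exists. A prime of $S$ lying over $\mathfrak q$ is not maximal, so it is the kernel of a homomorphism $S\to\C$. This homomorphism is given by a nontrivial even character $\chi$ modulo $N$ and the image $\lambda$ of $t$. Write $f_\chi,g_\chi\in\C[t]$ for the images of $f,g$. We have $\lambda\neq0$, and $P_l(\lambda)\neq0$ if $p\nmid l$, because $t$ and $P_l$ are then outside $\m$. Therefore
$$ g_\chi(\lambda^2)=0,\qquad g_\chi(\lambda^l)=0 $$
for all $l$ whose prime factors are less than $N$ and different from $p$. There are infinitely many such $l$, so $\lambda$ is a root of unity. Its order $n$ is a power of $p$, because the cyclotomic polynomial $\Phi_n$ lies in $\m$.

If $n\leq2$, then $g_\chi(1)=0$. This is impossible, since
$$ 2g_\chi(1)=f_\chi''(1)=\sum_{j=1}^{N-1}\chi(j)j^2=-2N\,L(-1,\chi)\neq0. $$

Suppose $n>2$. The integers $l$ above represent all of $(\Z/n)^\times$. For $p=2$ use $3$ and $5$, and for odd $p$ use a primitive root modulo $p^2$ less than $2p$. Thus $f_\chi$ vanishes at every primitive $n$-th root of unity. Choose an odd primitive character $\psi$ modulo $n$, and let $G=\sum_j\overline\psi(j)\lambda^j\neq0$ be the Gauss sum. For $0<s<1$,
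$$ G\sum_{i\geq1}\chi(i)\psi(i)s^i=\sum_{j\in(\Z/n)^\times}\overline\psi(j)\,\frac{f_\chi(\lambda^js)}{1-\lambda^{jN}s^N}. $$
Letting $s\to1$ gives $L(0,\chi\psi)=0$. This is impossible, as $\chi\psi$ is odd and primitive.
\end{proof}

\section{Modular curves}\label{SecModular}

\subsection{Eisenstein series}

Let $\HH$ be the upper half plane and $q=e^{2\pi\sqrt{-1}\,\tau}$. For $0<i<N$, put
\begin{equation}\label{Eis}
Y_i=-\frac{i^2(N-i)^2}{4N}+\sum_{d\equiv\pm i}\frac{d^3q^d}{1-q^d}-2\sum_{d\equiv0}\frac{d^3q^d}{1-q^d},
\end{equation}
where $d>0$ and the congruences are modulo $N$. These series are indexed by $i\in\Delta$ and are linearly independent. With $\zeta=e^{2\pi\sqrt{-1}/N}$, the Lipschitz summation formula gives
$$ Y_i=\frac{6N^3}{(2\pi)^4}\sum_{(m,n)\neq(0,0)}\frac{\zeta^{in}-1}{(Nm\tau+n)^4}. $$
It follows that $Y_i$ is a modular form of weight $4$ for $\Gamma_1(N)$, and that
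\begin{equation}\label{Diamond}
Y_i|_4\gamma=Y_{ai}\qquad\text{for }\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma_0(N).
\end{equation}
The terms with $n=0$ vanish, so $Y_i$ vanishes at all cusps in $\Gamma_0(N)\cdot0$.

\subsection{Differential invariants}\label{SubInv}

Let
\begin{equation}\label{Condition}
Y=\sum_{i\in\Delta}n_iY_i,\qquad\text{where } n_1>n_i>0\text{ for all }i\neq1.
\end{equation}
With a dot denoting $q\,d/dq$, put
$$ \rho_Y=\frac{\dot Y}{Y},\qquad h_Y=\frac{\dot\rho_Y}{2}-\frac{\rho_Y^2}{8},\qquad w_Y=\dot h_Y-\rho_Yh_Y, $$
$$ I_0=\frac{h_Y^3}{w_Y^2},\qquad I_1=\frac{h_Y}{w_Y}\dot I_0. $$
None of these changes when $Y$ is multiplied by a constant. If $Y\,d\tau^2$ is pulled back by a local biholomorphism $\gamma$, then $h_Y\,d\tau^2$ is replaced by its pullback plus a nonzero constant times the Schwarzian of $\gamma$. Hence $h_Y$ and $w_Y$ are meromorphic modular forms of weights $4$ and $6$. The constant term $\kappa$ of $Y$ is negative, and both $h_Y$ and $w_Y$ begin with $n_1q/2\kappa$. So $I_0$ and $I_1$ are rational functions on $X_1(N)$, and $I_0$ is not constant.

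\begin{lemma}\label{Birational}
The pair $(I_0,I_1)$ maps $X_1(N)$ birationally onto a plane curve $\Sigma$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a biholomorphism between small discs in $\HH$ which preserves $I_0$ and $I_1$. We must show that $\gamma$ is induced by an element of $\Gamma_1(N)$.

The map $\gamma$ preserves $dI_0/I_1$, which is a constant multiple of $(w_Y/h_Y)\,d\tau$. Since $h_Y=(w_Y/h_Y)^2I_0$, it preserves $h_Y\,d\tau^2$. Since $w_Y/h_Y$ is the logarithmic derivative of $h_Y/Y$, it multiplies $Y\,d\tau^2$ by a constant. Its Schwarzian therefore vanishes, and $\gamma\in\PGL_2(\C)$.

The functions $I_0$ and $I_0\circ\gamma$ glue to a meromorphic function on $\HH\cup\gamma^{-1}\HH$. But $I_0$ cannot be continued across a real point, because the orbits of $\Gamma_1(N)$ accumulate there. The same applies to $\gamma^{-1}$, so $\gamma\in\PSL_2(\R)$.

Let $\Gamma\subset\PSL_2(\R)$ be generated by $\gamma$ and $\Gamma_1(N)$. It preserves $I_0$, so it is discrete. It thus contains $\Gamma_1(N)$ with finite index and lies in $\PGL_2^+(\Q)$. For each prime $\ell$, it has a finite orbit, and hence a fixed point, on the tree of $\PGL_2(\Q_\ell)$. The fixed set of $\Gamma_1(N)$ is the standard vertex if $\ell\neq N$, and the standard edge if $\ell=N$. So $\Gamma$ is contained in one of
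$$ \PSL_2(\Z),\qquad W_N\PSL_2(\Z)W_N^{-1},\qquad\langle\Gamma_0(N),W_N\rangle, $$
where $W_N$ is the Fricke involution. In each of these groups, an element outside $\Gamma_0(N)$ sends $\infty$ into $\Gamma_0(N)\cdot0$, or sends $0$ into $\Gamma_0(N)\cdot\infty$. Now $Y$ vanishes on $\Gamma_0(N)\cdot0$, and by (\ref{Eis}) and (\ref{Diamond}) it vanishes nowhere on $\Gamma_0(N)\cdot\infty$. Hence $\gamma\in\Gamma_0(N)$.

By (\ref{Diamond}), $\sum n_iY_{ai}$ is proportional to $\sum n_iY_i$. As $n_1$ is the unique largest coefficient, $a\equiv\pm1\pmod N$.
\end{proof}

\subsection{The order of a cuspidal divisor}

The next lemma is a standard property of the Shimura covering.

\begin{lemma}\label{Order}
If $n(c_2-c_1)$ is a principal divisor on $X_1(N)$, then $2^{12n}\equiv1\pmod N$.
\end{lemma}

\begin{proof}
The group $\Delta=\Gamma_0(N)/{\pm\Gamma_1(N)}$ acts on $X_1(N)$, with $c_a=\langle a\rangle c_1$. The stabilizer of any point has order at most $3$. Let $S$ be the quotient of $X_1(N)$ by $\{\langle a\rangle:a^{12}\equiv1\}$. Then $S\to X_0(N)$ is a cyclic \'etale covering. Let $\sigma$ generate its group, of order $m$, and let $\sigma^j$ be the image of $\langle2\rangle$.

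A divisor $D$ on $S$ with zero image on $X_0(N)$ can be written as $(\sigma-1)D'$, where $D'$ is unique up to a pullback from $X_0(N)$. So $\deg D'$ is well defined modulo $m$. If $D$ is principal, it is the divisor of a function of norm one. By Hilbert's Theorem 90 we can then take $D'$ principal. For the image of $n(c_2-c_1)$ we have $\deg D'\equiv nj$. Hence $\sigma^{nj}=1$.
\end{proof}

\section{Genus one fibrations}\label{SecFib}

\subsection{The Yukawa coupling}

By a \textit{good fibration} we mean a flat morphism $\pi:X\to B$ from a smooth projective threefold to a smooth projective connected surface, with a relatively ample divisor $D$ of degree $N$ on the fibers, satisfying two conditions:
\begin{itemize}
\item every fiber has Kodaira type $\mathrm I_0$, $\mathrm I_1$ or $\mathrm I_2$;
\item at a fiber of type $\mathrm I_2$, the smoothing parameters of the two nodes are local coordinates on $B$.
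\end{itemize}
A fiber of type $\mathrm I_2$ has \textit{class} $i\in\Delta$ if its components have degrees $i$ and $N-i$. Let $n_i(X)$ be the number of such fibers.

Work over $\C$, and put $H=D-\frac1{2N}\pi^*\pi_*(D^2)$. Then $\pi_*(H^2)=0$ and
\begin{equation}\label{Cube}
H^3=D^3-\frac3{4N}\bigl(\pi_*(D^2)\bigr)^2.
\end{equation}
For a nonzero curve class $\beta$ contracted by $\pi$ we have $K_X\cdot\beta=0$. Let $\mathrm{GW}_\beta$ be the genus zero Gromov--Witten invariant without insertions. Summing over these classes, put
$$ Y_X=H^3+\sum_\beta(D\cdot\beta)^3\,\mathrm{GW}_\beta\,q^{D\cdot\beta}. $$

\begin{proposition}\label{Yukawa}
For every good fibration, $Y_X=\sum_{i\in\Delta}n_i(X)Y_i$.
\end{proposition}

\begin{proof}
We first reduce to one example for each $i$. Let $\mathcal H$ be the Hilbert scheme of curves of type $\mathrm I_0$, $\mathrm I_1$ or $\mathrm I_2$ embedded in $\P^{N-1}$ by a complete linear system of degree $N$. Both $\mathcal H$ and its universal curve are smooth. Put $\mathcal M=[\mathcal H/\PGL_N]$. The reducible curves of class $i$ form an irreducible substack $\mathcal M_i$ of codimension two. The complement of all the $\mathcal M_i$ has dimension one and finite stabilizers. Hence the $[\mathcal M_i]$ span $CH^2(\mathcal M)_\Q$.

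A good fibration gives a map $B\to\mathcal M$ transversal to the $\mathcal M_i$. Each coefficient of $Y_X$ is the degree of the pullback of a fixed class in $CH^2(\mathcal M)_\Q$. For the constant term this class is $\pi_*(H^3)$. For the coefficient of $q^d$ it is $d^3$ times the direct image of the virtual class of genus zero stable maps of degree $d$ to the fibers, whose formation commutes with base change. Thus $Y_X$ is a universal linear function of the $n_i(X)$.

Let $S\to\P^1$ be a rational elliptic surface with twelve nodal fibers, zero section $o$ and fiber class $\phi$. The fiber product $S\times_{\P^1}S$ has twelve nodes. Blowing up the graph of $-1$ gives a small resolution $X$, which is a projective Calabi--Yau threefold. Let $\pi:X\to S$ be the second projection. The zero section and the diagonal lift to sections $\sigma_1$ and $\sigma_2$. Each of the twelve reducible fibers consists of an exceptional curve, met by $\sigma_2$, and another component, met by $\sigma_1$. Put $j=N-i$ and $D=j\sigma_1+i\sigma_2$. This is a good fibration, and it suffices to prove $Y_X=12Y_i$.

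Both sections have normal bundle $-\phi$, and they meet transversally along $o$. Therefore
$$ D^3=-3ijN,\qquad\pi_*(D^2)=-(i^2+j^2)\phi+2ij\,o. $$
By (\ref{Cube}), $H^3=-3i^2j^2/N$. This is the constant term of $12Y_i$.

Let $G(d,l)$ be the sum of the $\mathrm{GW}_\beta$ over the contracted classes with $\sigma_1\cdot\beta=d$ and $(\sigma_2-\sigma_1)\cdot\beta=l$. We have $G(d,l)=0$ for $d<0$. For $l>0$, the multiple cover formula for $(-1,-1)$-curves gives $G(0,l)=12/l^3$.

We use two theorems of Li and Ruan on Calabi--Yau threefolds (\cite{LiRuan}, Theorems A and B). A flop preserves the invariant of every class which is not a combination of flopped curves. Under a conifold transition, the invariant of a nonzero class on the smoothing is the sum of the invariants of its lifts to the small resolution.

Fiberwise inversion identifies $X$ with its flop. It fixes $\sigma_1$ and sends $\sigma_2$ to $2\sigma_1-\sigma_2$ modulo $\pi^*\Pic S$. So $G(d,l)=G(d,-l)$ for $d>0$. The involution $(z,s)\mapsto(s-z,s)$ exchanges $\sigma_1$ and $\sigma_2$. It is regular on $X$, since it is an isomorphism in codimension one preserving the relatively ample divisor $\sigma_1+\sigma_2$. So $G(d,-l)=G(d-l,l)$. By induction, for $d,l>0$,
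$$ G(d,\pm l)=\begin{cases}12/l^3&\text{if }l\mid d,\\0&\text{otherwise.}\end{cases} $$

The fiber product is smoothed by composing one of the two maps to $\P^1$ with a general automorphism. The resulting fibration over $S$ is pulled back from a curve, so its invariants in contracted classes vanish. Hence $\sum_lG(d,l)=0$ for $d>0$, that is, $G(d,0)=-24\sum_{l\mid d}l^{-3}$. Since $D\cdot\beta=Nd+il$, these values give the nonconstant terms of $12Y_i$.
\end{proof}

\subsection{Construction of two fibrations}

\begin{proposition}\label{Existence}
There are good fibrations $X\to B$ and $X'\to B$, defined over $\Q$, with the following properties.
\begin{enumerate}
\item The generic fiber of $X'$ is $\Pic^2$ of that of $X$.
\item The numbers $n_i=n_i(X)$ satisfy {\rm(\ref{Condition})}, and $n_{2i}(X')=n_i$.
\item $B_\C$ is connected, contains no rational curve, and has $b_2\geq2$.
\item For both fibrations, the second rational cohomology of the complex threefold is spanned by the relatively ample divisor and $H^2(B_\C,\Q)$.
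\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal N$ be Hassett's moduli stack of genus one curves with $N$ marked points of weight $1/N$ \cite{Hassett}. It is a smooth proper Deligne--Mumford stack of dimension $N$, with projective coarse space and normal crossing boundary. Its curves are smooth or are cycles of rational curves. Every component carries a marked point, and the marked points may coincide. Put $\mathcal P=[\mathcal N/S_N]$. The sum $D$ of the marked points is relatively ample on the universal curve over $\mathcal P$.

We compute the degrees of the strata of curves with two components. Let $\Theta$ be the sum of the divisors on which two marked points coincide. It is ample on the smooth fibers $E^N/E$ of the $j$-invariant. The boundary is the image under a finite map of the toric variety of the permutohedron $\sum_{a<b}[0,e_a-e_b]$, and the pullback of $\Theta$ is the ample divisor given by this polytope. So we obtain an ample class $A$ on $\mathcal P$ by adding to $\Theta$ a large multiple of $j^*\O(1)$.

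The stratum given by a partition of the marked points into sets of sizes $i$ and $N-i$ is the quotient by an involution of a product of two such toric varieties. The permutohedron on $i$ letters has lattice volume $i^{i-2}$. The total $A$-degree of the strata of class $i$ is therefore
$$ \tfrac12N!\,(N-2)!\,b_ib_{N-i},\qquad b_i=i^{i-2}/i!. $$
The ratios $b_{i+1}/b_i=(1+1/i)^{i-2}$ strictly increase, so this degree strictly decreases for $1\leq i<N/2$.

Next we cut out a surface, using the method of Kresch and Vistoli \cite{KV} to avoid stabilizers. Take a vector bundle $\mathcal V$ on $\mathcal P$ on which the stabilizers act faithfully, for example the sum of $\pi_*\O(D)$ and the permutation representation of $S_N$. Take an abelian threefold $T$ over $\Q$, and put
$$ \mathcal W=\P(\mathcal V^{\oplus3}\oplus\O^{\oplus3})\times T. $$
The points of $\mathcal W$ with nontrivial stabilizer have codimension at least three. Let $\xi$ be ample relative to $\mathcal P$, and embed the coarse space by a multiple of $\xi+mA$ with $m\gg0$. Let $B$ be a general linear section of dimension two, defined over $\Q$. By Bertini's theorem, $B$ is smooth and geometrically connected, it avoids the stabilizers, and the universal curve restricts to a good fibration $X\to B$. Up to a common factor, the $n_i$ are polynomials in $m$ whose leading coefficients are the degrees computed above. This proves (\ref{Condition}).

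Suppose that $B$ meets a given fiber of $\mathcal W\to T$ in positive dimension. Then at least two of the hyperplanes defining $B$ contain a positive dimensional component of the intersection of that fiber with the preceding hyperplanes. This condition has codimension at least $4>\dim T$. So $B\to T$ is finite, and $B$ has no rational curve. The morphism $j:B\to\P^1$ is not constant, so $b_2(B)\geq2$.

We now construct $X'$. Over the complement $B^*$ of the finitely many points with reducible fiber, let $X'$ be the relative compactified Jacobian of degree two. On the \'etale $S_N$-covering of $B$ we have $D=\sum\sigma_a$ with sections $\sigma_a$. Let $D'$ be the sum of the sections $\O(2\sigma_a)$ of $X'$.

Consider a reducible fiber, with a component $Z$ of degree $i$. Choose a combination $M$ of the $\sigma_a$ of total degree $1$ and of degree $\lfloor2i/N\rfloor$ on $Z$. Over a punctured neighborhood, the Abel map twisted by $M$ is an isomorphism $X\to X'$. The pullback of $D'$ is linearly equivalent to $2D-NM$ modulo divisors from the base. Its degree on $Z$ is the residue of $2i$ modulo $N$, so it is ample on the reducible fiber. We extend $(X',D')$ by gluing in this copy of $X$. The result is the relative Proj of the direct image from $B^*$ of $\bigoplus_n\pi_*\O(nD')$, so it descends to $B$. It is a good fibration with $n_{2i}(X')=n_i$.

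It remains to prove (4). We work over $\C$. Let $U\subset B$ and $\mathcal P^\circ\subset\mathcal P$ be the loci of smooth curves, and let $V=R^1\pi_*\Q$ there. This local system is the same for $X$ and $X'$. It has no cohomology on $\mathcal M_{1,1}$, because of the automorphism $-1$. Also $H^1(E^N/E,\Q)$ has no $S_N$-invariants. Hence $H^0(\mathcal P^\circ,V)=H^1(\mathcal P^\circ,V)=0$.

A general linear surface section of a smooth quasi-projective variety has the same fundamental group as the variety (\cite{GM}, II.1.2). So $\pi_1(U)=\pi_1(\mathcal P^\circ\times T)$, and $H^1(U,V)=0$. By the Leray spectral sequence, $H^2(X_U)=H^2(U)\oplus\Q D$.

Now take $\alpha\in H^2(X)$. After subtracting a multiple of $D$ and a class from $B$, we may assume $\pi_*\alpha=0$ and $\pi_*(D\alpha)=0$. Then $\alpha$ vanishes on $X_U$, so it is a combination of the components of $X\setminus X_U$. These are pullbacks of curves in $B$. The same argument applies to $X'$.
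\end{proof}

From now on we fix these fibrations. We take $Y=Y_X$ in \S\ref{SubInv}, which determines the curve $\Sigma$.

\section{An additive invariant from quantum cohomology}\label{SecQuantum}

Let $\mathbf{Pic}$ be the Picard scheme of $X_1(N)$. Its components are abelian varieties. Hence every morphism from a rational variety to $\mathbf{Pic}$ is constant, and $\mathbf{Pic}(F)$ is unchanged by purely transcendental extensions of a field $F$. Moreover, a point over the fraction field of a regular noetherian $\C$-domain extends uniquely to that domain (\cite{BLR}, 8.4, Corollary 6).

\subsection{The divisor class of a connection}

Let $F\supset\C$ be a field with commuting $\C$-linear derivations $\partial_0,\dots,\partial_m$, not necessarily independent. A \textit{connection} over $F$ is a free $F[[z]]$-module $M$ of finite rank with commuting additive operators $D_i$ such that
$$ D_i(av)=z\,\partial_i(a)v+aD_iv\qquad(a\in F[[z]],\ v\in M). $$
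The reductions $C_i$ of the $D_i$ modulo $z$ are commuting linear maps.

Over $\overline F$, the decomposition of $M/zM$ into joint generalized eigenspaces lifts uniquely to a decomposition into connections $M_\lambda$, indexed by the joint eigenvalues $\lambda=(\lambda_i)$. To see this, apply the usual formal splitting lemma to a $\C$-linear combination $D$ of the $D_i$ which separates the eigenvalues. The commutators of the $D_i$ with the resulting projectors are linear, off-diagonal and commute with $D$, so they vanish. We call the $M_\lambda$ the \textit{blocks} of $M$.

Let $F^\infty$ be the field obtained from $F$ by adjoining variables $v_i^{(n)}$ for $0\leq i\leq m$ and $n\geq0$, and write $v_i=v_i^{(0)}$. It has a derivation defined by
$$ a'=\sum_iv_i\partial_ia\quad(a\in F),\qquad(v_i^{(n)})'=v_i^{(n+1)}. $$
This is differentiation along a generic arc.

A block $M_\lambda$ is \textit{admissible} if it satisfies the following four conditions.
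\begin{enumerate}
\item[(a)] Put $\nabla_i=(D_i-\lambda_i)/z$. The smallest $\overline F[[z]]$-submodule $\widetilde M$ of $M_\lambda[z^{-1}]$ which contains $M_\lambda$ and is stable under the $\nabla_i$ is finitely generated. The image $\ell$ of $M_\lambda$ in $V=\widetilde M/z\widetilde M$ is a line.

\item[(b)] The vectors $\xi\in\overline F^{\,m+1}$ for which $(\sum\xi_i(C_i-\lambda_i))^3$ vanishes on $M_\lambda/zM_\lambda$ form a proper subset containing exactly one hyperplane $\Xi$.

\item[(c)] Write $\nabla_\xi=\sum\xi_i\nabla_i$. Let $V_0\subset V$ be spanned by $\ell$, $\nabla_\xi\ell$ and $\nabla_\xi\nabla_{\xi'}\ell$ for $\xi,\xi'\in\Xi$. Let $\nabla$ be the connection on $V\otimes\overline F^\infty$, for the derivation $a\mapsto a'$, which equals $\sum v_i\nabla_i$ on $V$. If $s$ is a basis of $V_0$, written as a column, then $(s,\nabla s)$ is a basis of $V\otimes\overline F^\infty$.

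\item[(d)] Define matrices $A_0,A_1$ by $\nabla^2s+A_1\nabla s+A_0s=0$. Write
$$ A_0-\tfrac12A_1'-\tfrac14A_1^2=u+U, $$
with $u$ scalar and $U$ of trace zero. Then $U\neq0$, and $U'+\frac12[A_1,U]=\rho U$ for a scalar $\rho$. The elements
$$ h=\tfrac12\rho'-\tfrac18\rho^2-2u,\qquad w=h'-\rho h $$
are nonzero, $\iota=h^3/w^2$ is not in $\C$, and $(\iota,\,h\iota'/w)$ lies on $\Sigma$.
\end{enumerate}
A change of $s$ conjugates $u+U$ and $U'+\frac12[A_1,U]$ by the same matrix, so (d) is independent of $s$. By Lemma \ref{Birational}, an admissible block determines a point of $X_1(N)$ over $\overline F^\infty$. The sum of these points over all admissible blocks is invariant under $\operatorname{Gal}(\overline F/F)$. We denote its class by
$$ d(M)\in\mathbf{Pic}(F^\infty)=\mathbf{Pic}(F). $$
By definition, $d(M\oplus M')=d(M)+d(M')$ if $M$ and $M'$ have no joint eigenvalue in common.

Now let $F\subset E$, where $E$ has commuting derivations $\widetilde\partial_j$. Suppose that there are $\tau_0,\dots,\tau_m\in E$ such that the matrix $\mathsf J=(\widetilde\partial_j\tau_i)$ has rank $m+1$ and
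$$ \widetilde\partial_j|_F=\sum_i(\widetilde\partial_j\tau_i)\,\partial_i. $$
The \textit{pullback} $\tau^*M$ is $M\otimes E[[z]]$, with the operators which equal $\sum_i(\widetilde\partial_j\tau_i)D_i$ on $M$.

\begin{lemma}\label{Pullback}
The class $d(\tau^*M)$ is the image of $d(M)$ in $\mathbf{Pic}(E)$.
\end{lemma}

\begin{proof}
Regard $\mathsf J$ as a surjection onto $E^{m+1}$. Distinct joint eigenvalues remain distinct, so the blocks of $\tau^*M$ are the pullbacks of those of $M$. The extension $\overline F[[z]]\subset\overline E[[z]]$ is faithfully flat, so (a) is unchanged, and $V$ and $\ell$ are extended by scalars.

The subset in (b) is replaced by its inverse image under $\mathsf J$. If the subset is proper, a hyperplane in this inverse image must contain $\ker\mathsf J$. So (b) is unchanged, $\Xi$ is replaced by its inverse image, and $V_0$ is extended by scalars.

Finally, $v_i\mapsto\tau_i'$ defines an embedding of differential fields $\overline F^\infty\to\overline E^\infty$. Indeed, the positive order derivatives of the $\tau_i$ are algebraically independent over $\overline E$, since $\mathsf J$ has full rank. This embedding is compatible with $\nabla$, and hence with all the constructions in (c) and (d).
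\end{proof}

\subsection{The quantum connection}

Let $Z$ be a smooth connected projective complex variety. Choose a homogeneous basis $\phi_0=1,\dots,\phi_m$ of $H^{\mathrm{even}}(Z,\C)$, with coordinates $t_i$. Let $t_+$ denote the coordinates of the classes of degree at least four. For effective classes $\beta\in H_2(Z,\Z)/\text{torsion}$, introduce monomials $Q^\beta$, and put
$$ \deg Q^\beta=-K_Z\cdot\beta,\qquad\deg t_i=1-\tfrac12\deg\phi_i. $$
Let $G_Z$ be the ring of finite sums of homogeneous formal series in the $Q^\beta$ and $t_+$. Let $F_Z$ be its fraction field. The variables $t_+$ have negative degree, so in an element of $G_Z$ the coefficient of each $Q^\beta$ is a polynomial in $t_+$.

By the divisor equation, we may absorb the coordinates on $H^2$ into the $Q^\beta$. The big quantum product $*$ is then defined over $G_Z$. Put $\partial_0=0$. If $\deg\phi_i=2$, let $\partial_i$ multiply $Q^\beta$ by $\phi_i\cdot\beta$ and kill $t_+$. Otherwise let $\partial_i=\partial/\partial t_i$. The quantum connection is
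$$ M_Z=H^{\mathrm{even}}(Z,\C)\otimes F_Z[[z]],\qquad D_i=z\partial_i+\phi_i*. $$
By Lemma \ref{Pullback}, the class $d_Z=d(M_Z)\in\mathbf{Pic}(F_Z)$ does not depend on the basis. We now specialize it to a complex point.

Let $\T$ be the torus whose characters $\chi^\beta$ are indexed by $H_2(Z,\Z)/\text{torsion}$. Let $A$ be an ample divisor on $Z$, or the pullback of an ample divisor under a blow-up with smooth center. Only finitely many effective $\beta$ have given values of $A\cdot\beta$ and $K_Z\cdot\beta$. So we have an embedding
\begin{equation}\label{Embed}
G_Z\longrightarrow\C[\T][[y,t_+]],\qquad Q^\beta\longmapsto\chi^\beta y^{A\cdot\beta}.
\end{equation}
The point $d_Z$ extends to this regular ring. Its restriction to the torus $\{y=t_+=0\}$ is a constant, which we denote by $\mu(Z)\in\Pic X_1(N)$.

\begin{lemma}\label{Special}
The class $\mu(Z)$ is independent of $A$. If $A$ is ample, then {\rm(\ref{Embed})} factors through $\C[\T][t_+][[y]]$, and $d_Z$ equals $\mu(Z)$ on the whole locus $y=0$ of this ring.
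\end{lemma}

\begin{proof}
The second assertion holds because this locus is a rational variety. For the first, let $A$ be ample and let $A'$ be any other choice. The substitution $Q^\beta\mapsto\chi^\beta y^{A\cdot\beta}(y')^{A'\cdot\beta}$ embeds $G_Z$ in each of the regular rings
$$ \C[\T][t_+,y'][[y]]\qquad\text{and}\qquad\C[\T][y][[y',t_+]]. $$
The point $d_Z$ is constant on $\{y=0\}$ in the first ring, and on $\{y'=t_+=0\}$ in the second. The two constants agree, since both rings embed in $\C[\T][[y,y',t_+]]$. Setting $y'=1$ in the first ring gives the embedding for $A$. Setting $y=1$ in the second gives the embedding for $A'$.
\end{proof}

\subsection{Blow-ups}

We use the following theorem. In its statement, the quantum products depend on all the coordinates of cohomology.

\begin{theorem}[\cite{Iritani}, Theorem 1.1]\label{IritaniThm}
Let $\varphi:\widetilde Z\to Z$ be the blow-up along a smooth connected center $i:W\to Z$ of codimension $r\geq2$, with exceptional divisor $E$. Send the Novikov monomials of $Z$, $\widetilde Z$ and $W$ respectively to
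$$ Q^\beta,\qquad Q^{\varphi_*\beta}\mathsf q^{-E\cdot\beta},\qquad Q^{i_*\beta}\mathsf q^{-c_1(N_{W/Z})\cdot\beta/(r-1)}. $$
There is an invertible formal change of variables
$$ H^*(\widetilde Z)\longrightarrow H^*(Z)\oplus H^*(W)^{\oplus(r-1)},\qquad\widetilde\tau\longmapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2}), $$
defined over $\C[\mathsf q^{\pm1/(r-1)}][[Q]]$, with the following property. Over $\C[\mathsf q^{\pm1/(2r-2)}][[Q,\widetilde\tau]][[z]]$, the quantum connection of $\widetilde Z$ is isomorphic to the direct sum of the pullback of that of $Z$ by $\tau$ and the pullbacks of that of $W$ by the $\varsigma_j$. The change of variables and the isomorphism preserve parity.
\end{theorem}

\begin{lemma}\label{Blowup}
In this situation, $\mu(\widetilde Z)=\mu(Z)+(r-1)\mu(W)$.
\end{lemma}

\begin{proof}
Choose an ample divisor $A$ on $Z$. In Theorem \ref{IritaniThm}, set the odd coordinates to zero and take even parts. Set the root of $\mathsf q$ equal to $1$, and set $Q^\beta=y^{A\cdot\beta}$. We are then working over $\O[[z]]$, where $\O=\C[[y,\widetilde\tau]]$, with the derivations $\partial/\partial\widetilde\tau_j$.

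The ring $G_Z$ maps to $\O$ by $Q^\beta\mapsto y^{A\cdot\beta}e^{\tau\cdot\beta}$ and $t_+\mapsto\tau_+$. There are similar maps from $G_W$, using $A|_W$ and $\varsigma_j$, and from $G_{\widetilde Z}$, using $\varphi^*A$ and $\widetilde\tau$. All these maps are injective. Indeed, $(y,\widetilde\tau)$ is a coordinate system on $\O$, and so is $(y,\tau,\varsigma_0,\dots,\varsigma_{r-2})$ after subtracting constant terms. Injectivity then follows from the linear independence of distinct exponentials over polynomials.

Every joint eigenvalue of a quantum connection has $\lambda_0=1$. Viewed as covectors, the joint eigenvalues of $\tau^*M_Z$ and of the $\varsigma_j^*M_W$ are therefore nonzero. They lie in the spans of the components of $d\tau$ and of the $d\varsigma_j$, and these spans are independent. So no two summands share a joint eigenvalue. By Lemma \ref{Pullback}, the image of $d_{\widetilde Z}$ in $\mathbf{Pic}(\O)$ is the sum of the image of $d_Z$ and the $r-1$ images of $d_W$.

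Evaluate this equality at the closed point of $\O$. The map from $G_{\widetilde Z}$ factors through (\ref{Embed}), with $y$ and $t_+$ going to the maximal ideal. The other maps factor through the rings $\C[\T][t_+][[y]]$ of $Z$ and $W$, with $y\mapsto y$. The result follows from Lemma \ref{Special}.
\end{proof}

\begin{proposition}\label{Measure}
The invariant $\mu$ extends to an additive map on $K_0(\Var_\C)$. It satisfies $\mu(\L y)=\mu(y)$ for every class $y$, and it vanishes on varieties of dimension at most two.
\end{proposition}

\begin{proof}
We first show that $\mu(\P(V))=r\mu(Z)$ for a vector bundle $V$ of rank $r\geq2$ on $Z$. In $T=\P(V\oplus\O)\times\P^1$, the zero section gives subvarieties $W_0=Z\times\{0\}\subset W_1=Z\times\P^1$. We can blow up $W_0$ and then the strict transform of $W_1$, which is isomorphic to $W_1$. We can also blow up $W_1$ and then the inverse image of $W_0$, which is $\P(V)$ and has codimension two. Both procedures give the blow-up of the product of the two ideals. By Lemma \ref{Blowup},
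$$ \mu(T)+r\mu(Z)+(r-1)\mu(W_1)=\mu(T)+(r-1)\mu(W_1)+\mu(\P(V)), $$
as required.

It follows that $\mu(\widetilde Z)-\mu(E)=\mu(Z)-\mu(W)$ for every blow-up. By Bittner's theorem \cite{Bittner}, the group $K_0(\Var_\C)$ is presented by smooth projective varieties and these relations. So $\mu$ extends. Since $\mu(Z\times\P^1)=2\mu(Z)$, it is invariant under multiplication by $\L$.

If $\dim Z\leq1$, every block has rank at most two, so (b) fails. Let $Z$ be a surface with $K_Z$ nef. Then $G_Z$ has no elements of positive degree, so $H^a*H^b\subset H^{\geq a+b}$. Any product of three classes of positive degree vanishes, and again (b) fails. Every other smooth projective surface is obtained by blow-ups from such a surface, or from a projective bundle over a point or a curve. By resolution of singularities, $\mu$ vanishes on all varieties of dimension at most two.
\end{proof}

\subsection{An application to genus one fibrations}

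\begin{proof}[Proof of Proposition \ref{Key}]
By Propositions \ref{Existence} and \ref{Measure}, it remains to compute $\mu(X)$ and $\mu(X')$ over $\C$.

We have $H^2(X)=H^2(B)\oplus\C H$, and every rational curve in $X$ lies in a fiber. So every class with nonzero genus zero invariants is a multiple of the class $\beta_1$ of a fiber component of degree one. Put $q=Q^{\beta_1}$. Since $K_X\cdot\beta_1=0$ and $H^2(B)\cdot\beta_1=0$, the only three-point function with a quantum correction is $\int(H*H)H=Y(q)$. Let $\omega$ be the class of a point of $B$. By Poincar\'e duality and $\pi_*(H^2)=0$, the even quantum cohomology is
$$ \bigl(H^{\mathrm{even}}(B)\otimes F_X\bigr)[H]\big/\bigl(H*H-\tfrac1NY\omega\bigr). $$

There is a single block, with $\lambda=(1,0,\dots,0)$. The ring is graded and generated by $H^2$, so $\widetilde M$ is spanned by the $z^{-j}H^{2j}(X)$. This identifies $V$ with $H^{\mathrm{even}}(X)\otimes\overline F_X$, and $\ell$ with the span of $1$. On $V$ we have $\nabla_i=\partial_i+\phi_i*$ if $\deg\phi_i=2$, and $\nabla_i=\partial_i$ otherwise. Thus (a) holds.

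Suppose that the degree two part of $\sum\xi_i\phi_i$ is $aH+\gamma$, with $\gamma$ from $B$. The cube in (b) vanishes exactly when
$$ a\Bigl(Ya^2+3N\int_B\gamma^2\Bigr)=0. $$
The quadratic factor has rank $b_2(B)+1\geq3$, so it is irreducible. Hence (b) holds with $\Xi=\{a=0\}$, and $V_0=H^{\mathrm{even}}(B)\otimes\overline F_X$.

Write $vH+T$ for the degree two part of $\sum v_i\phi_i$, with $T$ from $B$, and put $\sigma=v'/v$. Then $q'=vq$, and $\nabla$ is linear over $H^{\mathrm{even}}(B,\C)$. We have $\nabla1=vH+T$, which gives (c), and
$$ \nabla^21=(\sigma+2T)\nabla1+T'-T^2-\sigma T+\tfrac1Nv^2Y\omega. $$
So $A_0$ and $A_1$ are multiplications by elements of a commutative ring, and
$$ A_0-\tfrac12A_1'-\tfrac14A_1^2=\tfrac12\sigma'-\tfrac14\sigma^2-\tfrac1Nv^2Y\omega. $$
Multiplication by $\omega$ is nonzero and nilpotent. Therefore
$$ u=\tfrac12\sigma'-\tfrac14\sigma^2,\qquad\rho=2\sigma+v\rho_Y,\qquad h=v^2h_Y,\qquad w=v^3w_Y. $$
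The block is admissible, and its point on $\Sigma$ is $(I_0(q),I_1(q))$.

The corresponding point of $X_1(N)$ is given by $q$-expansion at infinity. It is defined over $\C[[q]]$ and reduces to the cusp $\infty=c_1$. Under (\ref{Embed}), $q$ goes to a multiple of $y$. Hence $\mu(X)=c_1$.

The same computation applies to $X'$, with $Y_{X'}$ in place of $Y$. Choose $\gamma\in\Gamma_0(N)$ with first column $(2,N)$. By Propositions \ref{Yukawa} and \ref{Existence} and by (\ref{Diamond}),
$$ Y_{X'}=\sum_in_iY_{2i}=Y|_4\gamma. $$
The resulting point of $\Sigma$ is given by the $q$-expansions of $I_0\circ\gamma$ and $I_1\circ\gamma$. Hence $\mu(X')=\gamma\infty=c_2$.
\end{proof}

\section{Proof of the main theorem}\label{SecProof}

\begin{proof}[Proof of Theorem \ref{Main}]
By the theorem of Bang and Zsigmondy \cite{Zsigmondy}, every integer greater than $6$ is the order of $2$ modulo some prime. Choose $N$ so that $2$ has order $24p$ modulo $N$. In particular $N>24p$. By Lemma \ref{Order},
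\begin{equation}\label{Divides}
n(c_2-c_1)=0\ \text{ in }\Pic X_1(N)\quad\Longrightarrow\quad 2p\mid n.
\end{equation}

Take $B$, $X$, $X'$ and $\mu$ as in Proposition \ref{Key}. Apply Proposition \ref{Finite} to the generic fiber of $X$, over $K=\Q(B)$. The ideal $\mathfrak a$ is finitely generated, and relations in $K_0(\Var_K)$ spread out over an open subset of $B$. So there is a dense open $U\subset B$ such that $\mathfrak a$ annihilates
$$ y=(1+\L)([X'_U]-[X_U])\in K_0(\Var_\Q). $$
Let $\mathfrak b\subset\Z[t]$ be the annihilator of the image $y_k$ of $y$ in $K_0(\Var_k)$. It contains $\mathfrak a$.

We claim that $\mathfrak b\subset\m=(p,t-1)$. Suppose $s(\L)y_k=0$. This equality holds over a finitely generated subfield of $k$. Such a field embeds in $\C$, so $s(\L)y_\C=0$. The complements of $X_U$ and $X'_U$ have dimension at most two. Proposition \ref{Key} therefore gives
$$ 0=\mu(s(\L)y_\C)=2s(1)(c_2-c_1). $$
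By (\ref{Divides}), $p$ divides $s(1)$. This proves the claim.

By Proposition \ref{Finite}, $\m$ is a minimal prime over $\mathfrak b$. It is thus an associated prime of $\Z[t]/\mathfrak b\cong\Z[\L]\,y_k$. In other words, some $x\in\Z[\L]\,y_k$ has annihilator exactly $\m$. This class is nonzero and satisfies $px=0$ and $\L x=x$.
\end{proof}

\end{document}
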